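\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem \ref{rough}}
\newtheorem*{theoremB}{Theorem \ref{sharp}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}

\title[The Jordan constant of a disc]{The Jordan constant of a disc\\ and of real affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Smooth actions of finite groups on compact acyclic manifolds are studied. If the dimension $n$ is large, every group acting effectively is shown to have an abelian normal subgroup of index at most $(n+1)!$. This is the optimal bound known for linear groups. It determines the Jordan constants of the diffeomorphism group of the $n$-disc and of the group of polynomial automorphisms of $\mathbb R^n$ for all large $n$.
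\end{abstract}
\maketitle

\section{Introduction}
The \emph{Jordan constant} of a group is the least number $J$ such that each of its finite subgroups has an abelian normal subgroup of index at most $J$ (cf.\ \cite{Popov}). By a theorem of Collins \cite{Collins}, the Jordan constant of $\GL_n(\mathbb C)$ is $(n+1)!$ for $n\geq 71$. The extremal group is the symmetric group $\Sym(n+1)$ acting on a regular simplex.

A finite group acting smoothly on a disc need not have a fixed point \cite{Oliver}, so this theorem does not apply to nonlinear actions. In his work on a conjecture of Ghys, Mundet i Riera \cite{Mundet} proved that the Jordan constant of the diffeomorphism group of an acyclic manifold is nevertheless finite. We determine its value for discs of large dimension.

\subsection*{Main results}
Throughout, $M$ is a compact smooth $n$-manifold with boundary which has the integral homology of a point, and $G$ is a finite group acting smoothly and effectively on $M$.

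\begin{theoremA}
There is an absolute constant $c$ with the following property. If $A$ is a maximal abelian normal subgroup of $G$, then either $[G:A]\leq c\cdot n!$, or $A$ is the centralizer of a normal subgroup of $G$ isomorphic to $\Alt(n+1)$.
\end{theoremA}

In the second case $G/A$ embeds in the automorphism group of $\Alt(n+1)$. This leads to the exact constants.

\begin{theoremB}
For all sufficiently large $n$, the group $G$ has an abelian normal subgroup of index at most $(n+1)!$. The diffeomorphism group of the closed $n$-disc has Jordan constant $(n+1)!$, and so does the group of polynomial automorphisms of affine $n$-space over any subfield of $\mathbb R$.
\end{theoremB}

\begin{remark}
Finiteness of the Jordan constant for polynomial automorphisms follows from \cite{Mundet}, and also from the work of Prokhorov and Shramov \cite{PS} together with that of Birkar \cite{Birkar}. Finiteness theorems for homeomorphism groups are due to Csik\'os, Pyber and Szab\'o \cite{CPS}, and for simple groups acting on homology spheres to Guazzi and Zimmermann \cite{GZ}. As far as we know, the optimal constants were not known in any large dimension.

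From \cite{Mundet} we take the idea of replacing an abelian group by a single element with the same fixed set, so that the Lefschetz formula applies. Like \cite{Collins} and \cite{Mundet}, we use the classification of finite simple groups. We do not compute $c$. Compactness is used throughout, and no claim is made about spheres or about arbitrary diffeomorphisms of $\mathbb R^n$.
\end{remark}

We now outline the proof and list the results on which it relies.

\subsection*{Fixed point theory}
By Smith theory (cf.\ \cite{Bredon}), the fixed set of a $p$-group on a compact $\F_p$-acyclic manifold is $\F_p$-acyclic. In particular it is nonempty, connected and $\mathbb Q$-acyclic. Each $p$-subgroup $P\leq G$ therefore has a well-defined faithful representation $V_P$, the complexified tangent space at a point of $M^P$. These representations are compatible with restriction and with conjugation in $G$. The \emph{support} of $P$ is the sum of the nontrivial constituents of $V_P$. Its dimension $s(P)$ is the codimension of $M^P$, and we write $s(x)=s(\langle x\rangle)$. If $P'\leq P$ and $s(P')=s(P)$, then $M^{P'}=M^P$.

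If $g$ is a periodic diffeomorphism of a compact $\mathbb Q$-acyclic manifold $Z$, then $\chi(Z^g)=1$ by the Lefschetz formula. Hence
\begin{equation}\label{lef}
\text{every group of prime power order acting on $Z^g$ has a fixed point.}
\end{equation}
If $x\in G$ normalizes a $p$-subgroup $P$, then $x$ has a fixed point in $M^P$. Linearizing there, we obtain for $x$ of prime power order
\begin{equation}\label{comm}
s([x,y])\leq 2s(x)\qquad\text{for all }y\in P.
\end{equation}

We also need the following consequence of the work of Davis \cite[Chapters 8 and 10]{Davis}. A \emph{reflection} is an involution whose fixed set has codimension one.

\begin{proposition}\label{davis}
Let a finite group $W$ generated by reflections act smoothly and effectively on a compact $\F_2$-acyclic manifold $Y$. Then $Y^W$ is $\F_2$-acyclic.
\end{proposition}

Indeed, the mirrors separate $Y$, so $W$ is a Coxeter group with a fundamental chamber $X$. Davis's formula expresses $H_*(Y)$ as a direct sum of groups $H_*(X,X')$, in which every union $X'$ of walls of $X$ occurs. Thus $X$ and all nonempty unions of walls are $\F_2$-acyclic. By Mayer--Vietoris, so is the intersection $Y^W$ of the walls.

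\subsection*{Permutation groups}
For components, the generalized Fitting subgroup and coprime action we refer to \cite{Aschbacher}. We use three results on permutation groups of degree at most $d$.
\begin{itemize}
\item[(P1)] If every nontrivial element moves at least $D$ points, where $D\leq\log_2d$, then the order is at most $d^{10d/D}$ \cite{KPS}.
\item[(P2)] The order is at most $e^{O(d)}\prod m!$, the product being taken over the composition factors $\Alt(m)$ with $m\geq8$. This follows by passing to orbits and blocks from the bound $4^d$ for primitive groups not containing the alternating group \cite{PraegerSaxl}.
\item[(P3)] A primitive group has composition length $O(\log d)$ \cite{GPRV}.
\end{itemize}
We also use Mertens's estimates $\sum_{p\leq x}(\log p)/p=\log x+O(1)$ and $\sum_{p\leq x}1/p=O(\log\log x)$.

\subsection*{Outline of the proof}
Using Proposition \ref{davis}, we split off the part of $G$ which resembles a group of signed permutation matrices. If $r$ dimensions are left over, we show that the rest of $G$ contributes at most $r^{19r/20}$ to $[G:A]$, up to a constant.

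This estimate is proved one prime $q$ at a time. We use \eqref{lef} to find a point fixed by a large $q$-group and by most of $A$, and we count dimensions in its tangent space. Obtaining this point costs a factor which can be as large as $r^{r/2}$. The main observation is that the characters of $A$ responsible for this cost occupy dimensions which the $q$-group cannot use.

\section{Supports of $2$-subgroups}
In this section the nonabelian composition factors of $G$ are bounded in terms of supports. We begin by showing that the supports of many commuting subgroups cannot overlap.

Let $O$ be a normal subgroup of odd order of a group $H\leq G$. Let $L_1,\dots,L_k$ be pairwise commuting subgroups of $H/O$ of even order without subgroups of index two. Choose Sylow $2$-subgroups $T_i\leq L_i$ and lift $T=T_1\cdots T_k$ isomorphically to $H$. The \emph{pattern} of an irreducible constituent of $V_T$ is the set of indices $i$ for which $T_i$ acts nontrivially on it. Put $d_i=3$ if $L_i\cong\Alt(4)$ and $d_i=2$ otherwise.

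\begin{lemma}\label{overlap}
If a pattern $I$ occurs, the constituents with this pattern have total dimension at least $\prod_{i\in I}d_i$. In particular,
\[
|I|\leq\log_2s(T),\qquad k\leq s(T)/2,\qquad \sum_i s(T_i)\leq s(T)\log_2s(T).
\]
\end{lemma}
\begin{proof}
Call a representation of $T_i$ \emph{stable} if its character takes equal values on $L_i$-conjugate elements. By the focal subgroup theorem, a stable linear character is trivial. So the distinct irreducible constituents of a nonzero stable representation without fixed vectors have degrees adding up to at least $2$. For $\Alt(4)$ they add up to $3$.

Regard $V_T$ as a representation of $T_1\times\dots\times T_k$. Since $|O|$ is odd, conjugacy of $2$-elements lifts from $H/O$ to $H$, and $V_T$ is stable in each variable. The same holds for its part $U$ with pattern $I$. For $i\in I$ write $U=\bigoplus\tau\otimes U_\tau$, where $\tau$ runs through the distinct constituents for $T_i$. Each $U_\tau$ is stable in the remaining variables, and the first claim follows by induction on $|I|$. The others follow because every index belongs to some pattern and $2^{|I|}\geq2|I|$.
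\end{proof}

\subsection{Groups of Lie type}
\begin{lemma}\label{lie}
Let $L\leq G$ be quasisimple with Sylow $2$-subgroup $T$. If $L/Z(L)$ is not alternating, then $\log|L|=O(\sqrt{s(T)})$.
\end{lemma}
\begin{proof}
We may ignore finitely many groups and assume that $L$ is a quotient of a universal group of Lie type (cf.\ \cite{GLS}). If $L=\mathrm{Sz}(f)$, the nontrivial characters of $Z(T)$ are conjugate in $L$, so $s(T)\geq f-1$.

In all other cases there is a nontrivial homomorphism $\SL_2(f)\to L$ with $\log|L|=O(\log^2f)$. In large rank it is obtained by field extension inside a Levi subgroup of type $A$. We may assume $f>3$. Let $U$ be the image of a root subgroup of $\SL_2(f)$. Conjugation by the diagonal torus shows that $V_U$ contains at least $(f-1)/2$ distinct nontrivial characters. This suffices if $f$ is even.

If $f$ is odd, choose an element $t$ of prime power order in the image of the torus which acts nontrivially on $U$. It fixes no nontrivial character of $U$, and it has a fixed point in $M^U$. Hence $s(t)\geq(f-1)/4$. Either $t$ is a $2$-element, or it has odd order and is inverted by a $2$-element. By \eqref{comm} we have $s(T)\geq(f-1)/8$ in both cases.
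\end{proof}

\subsection{Alternating composition factors}
\begin{lemma}\label{chief}
A finite irreducible subgroup $H$ of $\GL_d(\mathbb C)$ has $O(\log^2d)$ nonabelian factors in a chief series.
\end{lemma}
\begin{proof}
First let $H$ be primitive, with Fitting subgroup $F$. Abelian normal subgroups are scalar, so $|F/Z(H)|\leq d^2$, and there are at most $\log_2d$ components. The group $H/Z(H)$ acts faithfully on the generalized Fitting subgroup, and $\log|\Aut(F/Z(H))|=O(\log^2d)$. Since outer automorphism groups of simple groups are solvable, $H$ has $O(\log^2d)$ nonabelian composition factors.

In general, choose a maximal chain of systems of imprimitivity. It yields a normal series of $H$ in which each factor $B$ is a subdirect product of copies of a normal subgroup of a primitive group, the copies being permuted transitively by $H$. One of these primitive groups is linear, the others are permutation groups, and the product of their degrees is $d$.

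If several normal subgroups cover a perfect section, then so does their iterated commutator, and hence their intersection. So a nonabelian chief factor of $H$ inside $B$ is not covered by all the kernels of the coordinate projections. By transitivity it contributes a composition factor to the first coordinate. The claim now follows from the primitive case and (P3).
\end{proof}

For a finite group $X$, let $\alpha(X)$ be the sum of the degrees $m$ of its composition factors $\Alt(m)$ with $m\geq8$.

\begin{lemma}\label{alt}
For every $\eps>0$ there is a number $s_0(\eps)$ with the following property. Let $N\lhd K\leq G$. Assume that $s(P)\leq R$ for all $2$-subgroups $P$ of $[K,K]$, and that $s(x)\geq s_0(\eps)$ for all $2$-elements $x\in K\setminus N$. Then $\alpha(K/N)\leq\eps R$.
\end{lemma}
\begin{proof}
Choose $X\leq K/N$ minimal with $\alpha(X)\geq\alpha(K/N)$. Every nonabelian composition factor of $X$ is alternating of degree at least $8$. Otherwise we could pass to the normalizer of a Sylow subgroup of the corresponding chief factor, by the Frattini argument. Let $\Alt(m_1)\times\dots\times\Alt(m_t)$ be the socle of $X$ modulo its solvable radical. The remaining nonabelian factors come from a subgroup of $\Sym(t)$. Comparing powers of $2$ shows that they contribute at most $2t$ to $\alpha(X)$. Since $\F_2^3\rtimes\GL_3(2)\leq\Alt(8)$, we obtain a subgroup $H\leq K$ and a surjection
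\[
\pi=(\pi_1,\dots,\pi_k):H\to(\F_2^3\rtimes\GL_3(2))^k,\qquad k\geq\alpha(K/N)/32,
\]
which is trivial on $H\cap N$.

Let $P$ be a Sylow $2$-subgroup of $\pi^{-1}(\F_2^{3k})$. By the Frattini argument we may assume $P\lhd H$. Replacing $P$ by $[P,H]$, we still have $\pi(P)=\F_2^{3k}$, and the support $U$ of $P$ has dimension at most $R$.

Every automorphism of $P$ induced by $H$ preserves the character of $U$, so it is induced by an element of $\GL(U)$. These elements form an algebraic group, which has a finite subgroup meeting every connected component \cite[Lemme 5.11]{BS}. We thus find a finite group $\tilde H\leq\GL(U)$ which contains $P$ as a normal subgroup and induces the same automorphisms on it as $H$. Its action on $\pi(P)$ gives a surjection $(\rho_1,\dots,\rho_k):\tilde H\to\GL_3(2)^k$.

Decompose $U$ into irreducible representations of $\tilde H$. We say that a summand \emph{sees} $i$ if $\rho_i$ is trivial on its kernel. By Lemma \ref{chief}, a summand of dimension $d$ sees $O(\log^2d)$ indices. As $\GL_3(2)$ is simple and nonabelian, there is $g\in\tilde H$ with $\rho_i(g)\neq1$ acting trivially on all summands which do not see $i$. Choose $y\in P$ with $\pi_i([y,g])\neq1$. Then $s([y,g])\geq s_0$, so the summands which see $i$ have total dimension at least $s_0$.

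Fix a large number $d_0$. The summands of dimension greater than $d_0$ together see $O(R\log^2d_0/d_0)$ indices. By double counting, there are $O(R\log^2d_0/s_0)$ other indices. Choosing first $d_0$ and then $s_0$ large gives $k\leq\eps R/32$.
\end{proof}

\section{The centralizer of the standard part}\label{centralizer}
From now on $A$ is a maximal abelian normal subgroup of $G$, with Sylow subgroups $A_p$.

\subsection{The standard part}
\begin{definition}
A component of $G$ is \emph{standard} if it is isomorphic to $\Alt(m)$ with $m\geq11$ and $s(x)=2$ for a double transposition $x$. A \emph{simple weight} is a character of $A_2$ of order two which occurs exactly once in $V_{A_2}$.
\end{definition}

Let $\Alt(m_1),\dots,\Alt(m_k)$ be the standard components and let $b$ be the number of simple weights. We denote by $G^\circ\lhd G$ the subgroup which centralizes all standard components and fixes all simple weights. It contains $A$, and
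\begin{equation}\label{standardindex}
[G:G^\circ]\leq k!\,b!\,m_1!\cdots m_k!.
\end{equation}
Put $r=n-b-\sum_i(m_i-2)$.

\begin{proposition}\label{split}
There are a $G^\circ$-invariant compact $\F_2$-acyclic submanifold $Z\subset M^{A_2}$ and a $G^\circ$-invariant decomposition
\[
TM|_Z=\mathcal E\oplus\bigoplus_j\mathcal S_j,\qquad \operatorname{rank}\mathcal E=r,
\]
with the following property. There are characters $\chi_j:G^\circ\to\{\pm1\}$ such that $g\in G^\circ$ acts on $\mathcal S_j|_{Z^g}$ as the scalar $\chi_j(g)$. In particular $r\geq0$, and $s(P)\leq r$ for every $p$-subgroup $P\leq G^\circ$ which has odd order or lies in $[G^\circ,G^\circ]$.
\end{proposition}
\begin{proof}
Let $\Phi_i\leq\Alt(m_i)$ be the four-group on the letters $1,2,3,4$. Its three nontrivial characters are conjugate under $\Alt(4)$, so each occurs exactly once in $V_{\Phi_i}$. By Lemma \ref{overlap} the supports of the $\Phi_i$ are mutually orthogonal. Hence the normal bundle of the $\F_2$-acyclic manifold $Y=M^{\Phi_1\cdots\Phi_k}$ is a sum of $3k$ line bundles.

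Let $W_i\cong\Sym(m_i-4)$ consist of the permutations of the letters $5,\dots,m_i$, the odd ones being multiplied by $(12)$. The group $W=\prod W_i$ acts on $Y$. This action is effective. Otherwise some $\Alt(m_i-4)$ would fix $Y$ pointwise, and being perfect it would act trivially on the normal lines as well.

The element $(12)(56)$ has a support of dimension two and exchanges two of the normal lines. It therefore acts on $Y$ as a reflection. By Proposition \ref{davis} the manifold $Y^W$ is $\F_2$-acyclic. At each of its points, $W$ acts on the tangent space of $Y$ as a linear reflection group. The nontrivial part of this representation is the sum of the standard representations of the $W_i$, of dimensions $m_i-5$.

Put $Z=(Y^W)^{A_2}$. As the bundles $\mathcal S_j$ we take the $3k$ normal line bundles, the $k$ bundles of standard representations, and the $b$ line bundles given by the simple weights. The last of these are independent of the others. Indeed, $A_2$ acts by a scalar on each standard representation, and conjugation by $\Alt(4)$ shows that it acts by the same character on the three lines belonging to $\Phi_i$. Let $\mathcal E$ be the orthogonal complement with respect to an invariant metric.

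Each $\mathcal S_j$ is a $G^\circ$-equivariant real line bundle, possibly tensored with a fixed vector space. This line bundle is orientable since $H^1(Z;\F_2)=0$, and $\chi_j$ is the action on its two orientations. Finally, $P$ has a fixed point in $Z$ because $\chi(Z)=1$, and all $\chi_j$ are trivial on $P$.
\end{proof}

The rest of this section is devoted to the following estimate.

\begin{proposition}\label{main}
There is an absolute constant $R_0$ such that $[G^\circ:A]\leq R^{19R/20}$ for every integer $R\geq\max(r,R_0)$.
\end{proposition}

We fix $\eps=1/\ell$, where $\ell$ is a large integer, and an integer $D\geq\max(10/\eps^2,2s_0(\eps))$. We put $D_1=10D/\eps$ and assume that $R\geq r$ is sufficiently large in terms of these numbers. A quantity is called \emph{negligible} if it is at most $R^{O(\eps R)}$. All implied constants are absolute.

\subsection{Components}
A component of $G^\circ$ is called \emph{big} if its central quotient is $\Alt(m)$ with $m>R^\eps$, and \emph{small} otherwise. In each component with central quotient $\Alt(m)$, $m\geq8$, we choose $\lfloor m/4\rfloor$ disjoint quadruples of letters. We apply Lemma \ref{overlap} to the preimages of the corresponding groups $\Alt(4)$. It shows that the degrees $m$ add up to at most $4R$. If the component is a double cover, all its quadruples belong to one pattern, so $m\leq4\log_2R+3$. Hence big components are simple.

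For the components $L$ with non-alternating central quotient, Lemmas \ref{overlap} and \ref{lie} and the Cauchy--Schwarz inequality give $\sum\log|L|=O(R\sqrt{\log R})$. There are at most $R/2$ components in all, and $|\Aut(L)|\leq|L|^2$ since $L$ has two generators. It follows that
\begin{equation}\label{smallcomp}
\prod_{L\text{ small}}|L|\cdot|\Aut(L)|\quad\text{is negligible.}
\end{equation}

Let $T_0$ be a Sylow $2$-subgroup of the product of the small components. Let $T$ be the product of $T_0$ and the four-groups on the chosen quadruples in the big components. We denote by $G_1$ the subgroup of $G^\circ$ which normalizes $T_0$ and centralizes the big components. There are at most $4R^{1-\eps}$ big components, so the Frattini argument gives
\begin{equation}\label{indexG1}
\log[G^\circ:G_1]\leq\sum_{\text{big}}m\log m+O(\eps R\log R).
\end{equation}

\subsection{The centralizer of $A$}
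Let $C$ be the centralizer of $A$ in $G^\circ$ and let $F=\prod P_p$ be its Fitting subgroup. By maximality of $A$, every characteristic abelian subgroup of $C$ lies in $A$. In particular $Z(F)=A$. The same remark applied to $Z_2(F)\cap[F,F]$ shows that $F$ has class at most two. If $[P_p,P_p]$ had exponent $p^a$ with $a\geq2$, the $p^{a-1}$-th powers would generate a noncentral characteristic abelian subgroup. So $P_p/A_p$ is elementary abelian.

Let $\Omega_p$ be the set of nontrivial characters of $A_p$ in $V_{P_p}$, and let $V_\lambda$ be the weight space of $\lambda\in\Omega_p$. The alternating form $\lambda([x,y])$ on $P_p/A_p$ has a nondegenerate quotient $X_\lambda$, of dimension $2e_\lambda$ say. The group $P_p/A_p$ embeds in $\prod X_\lambda$. The irreducible constituents of $V_\lambda$ have degree $p^{e_\lambda}$, so Proposition \ref{split} applied to $[P_p,P_p]$ gives
\begin{equation}\label{heis}
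\sum_{e_\lambda\geq1}p^{e_\lambda}\leq R.
\end{equation}
Let $\eta_p$ be the number of $\lambda\in\Omega_p$ with $e_\lambda=1$. Let $C_0$ be the subgroup of $C$ which normalizes every component and centralizes the big ones.

\begin{lemma}\label{indexC}
We have $\log[C_0:A]\leq\frac32\sum_{p>R^{2\eps}}\eta_p\log p+O(\eps R\log R)$.
\end{lemma}
\begin{proof}
By \eqref{smallcomp} we may replace $C_0$ by the centralizer $C_1$ of all components in $C$. This group acts symplectically on each $X_\lambda$, and $|X_\lambda|\cdot|\mathrm{Sp}(X_\lambda)|\leq p^{5e_\lambda^2}$. By \eqref{heis}, the product of these numbers over all $(p,\lambda)$ with $p\leq R^{2\eps}$ or $e_\lambda\geq2$ is negligible.

For $p>R^{2\eps}$ there remain $\eta_p/2$ planes $X_\lambda=X_{\lambda^{-1}}$. Each contributes at most $p^2$ to $[F:A]$. Call a plane \emph{full} if $C_1$ induces $\SL_2(p)$ on it. If it is not full, Dickson's classification shows that $C_1$ acts on its semisimplification through a group of order at most $3p$. The total number of planes is $O(R\log\log R)$.

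Let $C_2\lhd C_1$ be the kernel of the actions on the spaces of the first paragraph and on the semisimplifications of the planes which are not full. It remains to show that $[C_2:F]$ is negligible.

The elements of $C_2$ acting trivially on all full planes stabilize a normal series of $F$ and centralize the components. They form a nilpotent normal subgroup of $C$, which is therefore $F$. The image of $C_2$ on a full plane is normal in $\SL_2(p)$. So, modulo a central $2$-group of negligible order, $C_2/F$ is a product of groups $\mathrm{PSL}_2(p_i)$, $1\leq i\leq h$, with $R^{2\eps}<p_i\leq R$.

The last term $H$ of the derived series of $C_2$ centralizes $P_2$. Hence $H$ modulo the odd part of $H\cap F$ is a central product of $h$ quasisimple groups. The $i$-th of them contains a $2$-element $x$ acting nontrivially on a full plane $X_\lambda$. For a suitable $y\in P_{p_i}$, the element $[x,y]$ is nontrivial in $X_\lambda$, so it has at least $p_i$ distinct eigenvalues on $V_\lambda$. By \eqref{comm} we have $s(x)\geq(p_i-1)/2$. Lemma \ref{overlap} now gives $h=O(R^{1-2\eps}\log R)$, and $R^{3h}$ is negligible.
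\end{proof}

\subsection{Generic elements}
Let $p$ be odd. Then $\sum_{\lambda\in\Omega_p}\dim V_\lambda\leq R$. For $a\in A_p$ put $\Omega(a)=\{\lambda\in\Omega_p\mid\lambda(a)\neq1\}$.

\begin{definition}
The \emph{core} $\Gamma_p$ is the largest subset of $\Omega_p$ which meets each set $\Omega(a)$ either not at all or in more than $D$ points. We put $u_p=|\Gamma_p|+p\eta_p$.
\end{definition}

The core exists because the defining property is preserved by unions. It is invariant under $G$ and under inversion. If $g\in G$ moves a point of $\Gamma_p$, then for a suitable $a$ the set $\Omega([a,g])\cap\Gamma_p$ is nonempty, and it consists of points moved by $g$. So $g$ moves more than $D$ points of $\Gamma_p$. If $g$ is a $2$-element, \eqref{comm} also gives $s(g)>D/2$.

For $2\leq j\leq\ell-1$ consider the interval $I_j=(R^{j\eps},R^{(j+1)\eps}]$. In each $I_j$ we choose a prime for which $u_p$ is maximal. We call it a \emph{test prime} and denote the maximum by $u(j)$. Note that $u(j)\leq2R$. The primes $p>D$ which are not test primes are called \emph{ordinary}.

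For every odd prime $p$ we now choose an element $x_p\in P_p$ and a subset $B_p\subset\Omega_p$. We write $A_p'$ for the intersection of the kernels of the characters in $B_p$.

For $p\leq D$, take a maximal family of elements $a\in A_p$ whose sets $\Omega(a)$ are nonempty, pairwise disjoint and of size at most $D_1$. Let $x_p$ be their product and put $B_p=\Omega_p\setminus\Omega(x_p)$. The other primes are treated in the next two lemmas.

\begin{lemma}\label{ordinary}
If $p$ is ordinary, there is $x_p\in A_p$ such that $B_p=\Omega_p\setminus\Omega(x_p)$ is contained in $\Gamma_p$ and has at most $|\Gamma_p|/p$ elements.
\end{lemma}
\begin{proof}
By averaging, some $x\in A_p$ lies in the kernel of at most $|\Gamma_p|/p$ characters of the core. The core is obtained from $\Omega_p$ by successively removing sets $S_1,S_2,\dots$ of size at most $D$, where $S_i$ is the intersection of some $\Omega(a_i)$ with the set remaining at that stage.

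We go through these sets in reverse order. Each $\lambda\in S_i$ is trivial on at most one of the elements $xa_i^j$, $0\leq j<p$. Since $p>D$, we can replace $x$ by one of these elements on which no $\lambda\in S_i$ is trivial. This does not change the values of the characters in the core or in the sets already treated.
\end{proof}

In both of these cases $x_p\in A_p'$, and $M^{x_p}=M^{A_p'}$ because the supports agree.

\begin{lemma}\label{test}
If $p$ is a test prime, there are $x_p\in P_p$ and $B_p\subset\Omega_p$ with the following properties.
\begin{enumerate}
\item The set $B_p$ contains $\Gamma_p$ and all $\lambda$ with $e_\lambda\geq1$, and $|B_p\setminus\Gamma_p|\leq5R/p$.
\item We have $M^{x_p}\subset M^{A_p'}$.
\item Among the eigenspaces of $x_p$ on the $A_p'$-fixed part of $V_{P_p}$, those with eigenvalue different from $1$ and dimension less than $R^{1+\eps}/p$ have total dimension at least $u_p-3\eps R$.
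\end{enumerate}
\end{lemma}
\begin{proof}
Let $U$ be the sum of the spaces $V_\lambda$ with $\lambda\in\Gamma_p$ and $\dim V_\lambda\leq1/\eps$, and of those with $e_\lambda=1$ and $\dim V_\lambda\leq p/\eps$. The two families are disjoint, and $\dim U\geq u_p-2\eps R$.

Put $x=x_0a$ with $x_0\in P_p$ and $a\in A_p$ independent and uniformly distributed. The eigenvalues of $x_0$ on a summand $V_\lambda$ of $U$ have multiplicity at most $1/\eps$, unless $e_\lambda=1$ and $x_0$ is trivial in $X_\lambda$. This exception has probability $p^{-2}$.

Now fix $x_0$ and an eigenvector $v\in V_\lambda$ of $x_0$. The eigenvalue of $x$ on $v$ equals $1$ with probability at most $1/p$. The same bound holds for the probability that it equals the eigenvalue on a given eigenvector in another weight space. Only the support of $P_p$ matters here, and its dimension is at most $R$. By Markov's inequality, the expected proportion of $U$ not lying in eigenspaces of the kind described in (3) is at most
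\[
\frac1{p^2}+\frac1p+\Bigl(\frac1\eps+\frac Rp\Bigr)\frac p{R^{1+\eps}}\leq\frac\eps4 .
\]
The fixed space of $x$ in $\bigoplus_{\lambda\in\Omega_p}V_\lambda$ has expected dimension at most $R/p$.

Hence there is an element $x_p$ for which the above proportion is at most $\eps$ and this fixed space has dimension at most $4R/p$. Let $B_p$ consist of $\Gamma_p$, the characters with $e_\lambda\geq1$, and those for which $x_p$ has a nonzero fixed vector in $V_\lambda$. Then (1) and (3) hold. Every vector fixed by $x_p$ is fixed by $A_p'$, which gives (2).
\end{proof}

Let $G_2$ be the subgroup of $G_1$ which preserves every $B_p$ and which, for each test prime $p$, acts trivially on $B_p$ and on $P_p/A_p$. It contains $F$.

The conditions for $p\leq D$ cost an index of at most $2^{DR}$. A test prime costs at most $R^{10R/D}R^{5R/p}p^{O(R/p)}$, by (P1), Lemma \ref{test}(1) and \eqref{heis}. The product of these factors is negligible. For an ordinary prime, $B_p$ is closed under inversion, so the cost is at most
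\[
\binom{|\Gamma_p|/2}{|B_p|/2}\leq(ep)^{|\Gamma_p|/2p}.
\]
There is no cost if $p>R$. Therefore
\begin{equation}\label{indexG2}
\log[G_1:G_2]\leq\sum_{R^{2\eps}<p\leq R}\frac{|\Gamma_p|}{2p}\log p+O(\eps R\log R).
\end{equation}

The group $G_2$ normalizes $A'=A_2\times\prod_{p\text{ odd}}A_p'$. Let $K$ be the kernel of the action of $G_2$ on $A'$ and on the set of components. Let $N$ be the subgroup of $K$ which fixes every $B_p$ pointwise.

\begin{lemma}\label{indexK}
The index $[K:N]$ is negligible.
\end{lemma}
\begin{proof}
Let $p\leq D$. The group $K$ centralizes the members $a$ of the chosen maximal family, so it preserves their sets $\Omega(a)$. A subgroup of index at most $D_1^R$ fixes these sets pointwise. An element $g$ of this subgroup moves either no point or more than $D_1$ points of $\Omega_p$. Otherwise a commutator of $g$ with an element of $A_p$ would enlarge the family. By (P1), the image of $K$ in $\Sym(\Omega_p)$ has order at most $D_1^RR^{10R/D_1}$. The product over all $p\leq D$ is negligible.

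The test primes contribute nothing. Let $\bar K$ be the group induced by $K$ on the disjoint union of the sets $B_p$ for ordinary $p$. Its degree is $O(R\log\log R)$. Since $B_p\subset\Gamma_p$, every $2$-element $x$ with nontrivial image in $\bar K$ satisfies $s(x)>D/2\geq s_0(\eps)$. Lemma \ref{alt} gives $\alpha(\bar K)\leq\eps R$, and $|\bar K|$ is negligible by (P2).
\end{proof}

\subsection{Counting dimensions at a fixed point}
Let $q$ be a prime and let $Q$ be a Sylow $q$-subgroup of $G_2$. It contains $P_q$. Let $Q_0$ be the kernel of the action of $Q$ on $A'A_q$ and on the set of components, and write $[Q:Q_0]=q^{v_q}$.

The group $N$ acts trivially on $A_2$, and on $A_p'$ and $A_p/A_p'$ for odd $p$. So it acts on each $A_p$ through a $p$-group. Hence $Q_0\cap N=Q\cap N\cap C$, and $[Q\cap K:Q_0]$ is at least the $q$-part of $[N:N\cap C]$. This shows
\begin{equation}\label{indexsylow}
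[G_2:K]\cdot[N:N\cap C]\leq\prod_qq^{v_q}.
\end{equation}
We denote by $\sigma_q$ the sum of the degrees $m$ of those big components for which $m\geq q/\eps$.

\begin{lemma}\label{count}
We have $v_q\leq2R/(q-1)$ for all $q$, and $v_q=0$ for $q>R$. If $q\in I_j$ is not a test prime, then
\[
q\eta_q+\tfrac98\bigl((q-1)v_q+\sigma_q\bigr)+u(\ell+1-j)\leq R+O(\eps R).
\]
\end{lemma}
\begin{proof}
If $q$ is as in the last assertion, let $z$ be an element of the product of the big components with $z^q=1$ which, in each component $\Alt(m)$, permutes $q\lfloor m/4q\rfloor$ of the chosen quadruples in cycles of length $q$ and fixes all other letters. For the other primes put $z=1$. The $q$-group $\tilde Q=Q\times\langle z\rangle$ normalizes $T$.

\emph{The fixed point.} The manifold $Z^T$ is $\F_2$-acyclic and is preserved by $\tilde Q$. It is also preserved by $g=\prod x_p$, the product being taken over all odd $p\neq q$. We have $M^g=\bigcap M^{x_p}$.

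If $p$ is not a test prime, then $M^{x_p}=M^{A_p'}$ is $\tilde Q$-invariant. If $p$ is a test prime, then $\tilde Q$ acts trivially on $P_p/A_p$ and on $A_p/A_p'$. By coprime action it centralizes $P_p/A_p'$. So it commutes with $x_p$ on $M^{A_p'}$, and it preserves $M^{x_p}$ by Lemma \ref{test}(2).

By \eqref{lef} there is a point $y\in Z$ fixed by $g$ and by the group $H=\langle T,A',\tilde Q\rangle$. Put $V=\mathcal E_y\otimes\mathbb C$, so that $\dim V\leq R$. By a \emph{weight} we now mean a character of $A'A_q$. The weights on the bundles $\mathcal S_j$ are fixed by $Q$. Hence $Q/Q_0$ acts faithfully on the union of the at most $R$ weights of $V$ and the at most $R/2$ components of $G^\circ$. This proves the first two assertions. For the last one we construct four mutually orthogonal subspaces of $V$.

\emph{Moved weights.} Let $\nu$ be the number of pairs $\{\lambda,\lambda^{-1}\}$ which are moved by $Q$ and whose weight spaces in $V$ have total dimension at least two. Let $Q_1$ be the kernel of the action of $Q$ on these pairs.

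We claim that $Q_1$ centralizes $A'A_q$. Since $q$ is odd, it suffices to consider a weight $\lambda$ of order two which occurs exactly once in $V$. As a character of $A_2$ it is not a simple weight. So it also occurs on some $\mathcal S_j$, or it is the restriction to $A_2$ of a non-real weight of $V$. In both cases $Q_1$ fixes it, which proves the claim.

Let $U_1$ be the sum of the weight spaces of dimension less than $q$ which are moved by $Q$. Then $\dim U_1\geq2\nu-2R/q$.

\emph{The group $P_q$.} Let $U_2$ be the sum of the $A_q$-weight spaces $V_\lambda\subset V$ with $e_\lambda=1$ and $\dim V_\lambda<q^2$. Then $\dim U_2\geq q\eta_q-R/q$.

\emph{Moved factors of $T$.} The group $T$ is a product of Sylow subgroups of small components and of four-groups. These factors are permuted by $Q_1\times\langle z\rangle$. Suppose that $\gamma$ factors of the first kind and $\beta$ of the second kind are moved. Then
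\[
(q-1)v_q\leq\nu+\gamma\qquad\text{and}\qquad4\beta\geq(1-4\eps)\sigma_q.
\]
Let $U_3\subset V$ be the support of the product of the moved factors, and apply Lemma \ref{overlap} to these factors. A pattern with $\gamma'$ factors of the first kind and $\beta'$ of the second occupies a dimension of at least $2^{\gamma'}3^{\beta'}$. This is at least $\frac98(\gamma'+4\beta')$ unless $(\gamma',\beta')=(0,1)$.

Big components are not standard, so each four-group has a support of dimension at least $6$. Either it belongs to a pattern with at least two elements, or its one-element pattern occupies a dimension of at least $6$. Summing over the patterns, we obtain $\dim U_3\geq\frac98(\gamma+4\beta)$.

A nonempty pattern has at most $\log_2R<q$ elements. It is therefore not invariant under $Q_1\times\langle z\rangle$, and its orbit has length at least $q$. Weight spaces of $A'A_q$ and of $A_q$ are invariant under $T$, $P_q$, $Q_1$ and $z$. So a weight space of $A'A_q$ which is not orthogonal to both $U_2$ and $U_3$ has dimension at least $q$. Since $T$ commutes with $P_q$, a space $V_\lambda$ with $e_\lambda=1$ which is not orthogonal to $U_3$ has dimension at least $q^2$. Thus $U_1$, $U_2$ and $U_3$ are mutually orthogonal.

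On an $H$-invariant subspace of dimension less than $q$, the group $\tilde Q$ fixes all weights and patterns, and $P_q$ acts through an abelian quotient. Such a subspace is orthogonal to $U_1$, $U_2$ and $U_3$.

\emph{The test prime.} Let $p$ be the test prime in $I_{\ell+1-j}$, so that $pq>R^{1+\eps}$. The element $x_p$ fixes $y$ and commutes with $H$ on $V^{A_p'}$. Its eigenspaces there are $H$-invariant. Let $U_4$ be the sum of those of dimension less than $q$. It is orthogonal to $U_1$, $U_2$ and $U_3$, and $\dim U_4\geq u(\ell+1-j)-3\eps R$ by Lemma \ref{test}(3).

Adding the four dimensions proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
The degrees of the big components add up to at most $4R$, so Mertens's estimate gives
\[
\sum_{\text{big}}m\log m\leq\sum_{R^{2\eps}<q\leq R}\sigma_q\frac{\log q}q+O(\eps R\log R).
\]
Consider the chain $G^\circ\geq G_1\geq G_2\geq K\geq N\geq N\cap C\geq A$, and note that $N\cap C\leq C_0$. We combine \eqref{indexG1}, \eqref{indexG2}, \eqref{indexsylow} and Lemmas \ref{indexC} and \ref{indexK}. By the first assertion of Lemma \ref{count}, the primes $q\leq R^{2\eps}$ and the test primes contribute a negligible factor. With $w_q=(q-1)v_q+\sigma_q$ we obtain
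\[
\log[G^\circ:A]\leq\sum_{j=2}^{\ell-1}\sum_{q\in I_j}\Bigl(q\eta_q+w_q+\frac{u_q}2\Bigr)\frac{\log q}q+O(\eps R\log R),
\]
where the test primes are omitted from the sum.

Let $q\in I_j$ and $j'=\ell+1-j$. Up to errors $O(\eps R)$, Lemma \ref{count} gives $w_q\leq\frac89(R-u(j')-q\eta_q)$ and $q\eta_q\leq R-u(j')$. We also have $q\eta_q\leq u_q\leq u(j)$. Hence, up to the same error,
\begin{align*}
q\eta_q+w_q+\frac{u_q}2&\leq\frac89\bigl(R-u(j')\bigr)+\frac1{18}\bigl(u(j)+R-u(j')\bigr)+\frac{u(j)}2\\
&=\frac{17}{18}R-\frac{17}{18}u(j')+\frac{10}{18}u(j).
\end{align*}
The sum of $(\log q)/q$ over $I_j$ is $\eps\log R+O(1)$, and $j\mapsto j'$ permutes $\{2,\dots,\ell-1\}$. The terms involving $u$ therefore add up to at most $O(\eps R\log R)$, and
\[
\log[G^\circ:A]\leq\Bigl(\frac{17}{18}+O(\eps)\Bigr)R\log R.
\]
Since $17/18<19/20$, it remains to choose $\eps$ small.
\end{proof}

\section{Groups of maximal index}
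The estimate of Section \ref{centralizer} reduces the problem to groups with a single very large standard component. The group $\Alt(n+2)$ has order greater than $(n+1)!$ and has to be excluded by a separate argument.

\subsection{The group $\Alt(n+2)$}
\begin{lemma}\label{nplus2}
A standard component $\Alt(m)$ satisfies $m\leq n+1$.
\end{lemma}
\begin{proof}
Since $r\geq0$, we have $m\leq n+2$. Assume $n=m-2$. Then $\Alt(m)$ has no fixed point in $M$, because it has no faithful representation of degree less than $m-1$.

We first consider $h\geq5$ disjoint transpositions and the group $B$ of their even products. A nontrivial character of $B$ corresponds to a partition of the $h$ transpositions into two parts. If both parts have at least two elements, then more than two conjugates of this character are nontrivial on a given double transposition $x\in B$. Since $s(x)=2$, the support of $B$ consists of the $h$ coordinate characters, each occurring once. In particular, a product of $j$ of the transpositions has a support of dimension $j$.

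\emph{The case of even $m$.} Take $h=m/2$. The $\F_2$-acyclic manifold $M^B$ has dimension $h-2$. The group $\Sym(h)$ permuting the $h$ pairs of letters acts on it, and its transpositions are double transpositions in $\Alt(m)$. Such an element exchanges two of the $h$ normal lines. By symmetry it acts on the others by a common sign, which must be $+1$. So it is a reflection of $M^B$.

Two disjoint transpositions of $\Sym(h)$ give different reflections, since their product has a support of dimension four. Hence $\Sym(h)$ acts effectively. By Proposition \ref{davis} it has a fixed point in $M^B$, which is impossible in dimension $h-2$.

\emph{The case of prime $m$.} Let $g$ be an $m$-cycle. If $m\equiv3\pmod4$, the normalizer of $\langle g\rangle$ and complex conjugation together permute the nontrivial characters of $\langle g\rangle$ transitively. This gives $n\geq m-1$, a contradiction.

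If $m\equiv1\pmod4$, then $g$ is inverted by a product $w\in\Alt(m)$ of $h=(m-1)/2$ transpositions. The two elements have a common fixed point. Since $M^w=M^B$, the stabilizer of this point is a primitive group containing a double transposition. By Jordan's theorem on primitive groups it is $\Alt(m)$, a contradiction.

\emph{The case of odd composite $m$.} Let $p$ be a prime divisor of $m$, so that $2p\leq m-4$. At a point of $Z$, the group $\Alt(m-4)$ acts by the sum of its standard representation and a trivial one. Comparing dimensions there shows that the connected fixed set of a $p$-cycle is fixed by the alternating group on its $p$ letters. It also shows that disjoint $p$-cycles have orthogonal supports. Thus a point fixed by an element of order $p$ is fixed by the alternating group on each of its cycles.

Let $H\leq\Alt(m)$ be the stabilizer of a fixed point of an $m$-cycle $g$. By what we have just seen, $H$ contains $3$-cycles. They generate a product of groups $\Alt(\Delta)$, where the sets $\Delta$ form a system of blocks. There is more than one block since $H\neq\Alt(m)$. Let $p$ be a prime dividing the number of blocks. A power of $g$ permutes the blocks in cycles of length $p$, and its $p$-th power is even on each block. After multiplication by an element of $\prod\Alt(\Delta)$ it has order $p$. Hence $H$ contains a $3$-cycle meeting several blocks, a contradiction.
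\end{proof}

\subsection{Classification}
\begin{theorem}\label{rough}
There is an absolute constant $c$ with the following property. If $A$ is a maximal abelian normal subgroup of $G$, then either $[G:A]\leq c\cdot n!$, or $A$ is the centralizer of a normal subgroup of $G$ isomorphic to $\Alt(n+1)$.
\end{theorem}
\begin{proof}
Proposition \ref{main} gives $[G^\circ:A]=O(r!)$. Put $t=b+r$ and $a_i=m_i-2$, and assume $a_1\geq\dots\geq a_k\geq9$. Then $n=t+\sum a_i$, and by \eqref{standardindex}
\[
[G:A]=O(k!\,t!\,m_1!\cdots m_k!).
\]
We distinguish four cases.
\begin{itemize}
\item If $k=0$, then $t=n$ and the bound is $O(n!)$.
\item If $k\geq2$, put $n_j=t+a_1+\dots+a_j$. Then
\[
\frac{k!\,t!\,m_1!\cdots m_k!}{n!}=\prod_{j=1}^k j(a_j+1)(a_j+2)\binom{n_j}{a_j}^{-1}.
\]
For $j\geq2$ we have $9\leq a_j\leq n_j/2$, so the $j$-th factor is at most $n_j^3/\binom{n_j}9\leq1$. The product of the first and the last factor is at most $(n+2)^2n^3/\binom n9$, which is bounded.
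\item If $k=1$ and $t\geq2$, then $t!\,m_1!=(n+2)!/\binom{n+2}t\leq2\cdot n!$.
\item If $k=1$ and $t\leq1$, then $t=1$ and $m_1=n+1$ by Lemma \ref{nplus2}. The standard component is normal in $G$, and its centralizer is $G^\circ$ because $b\leq1$. The bundle $\mathcal E$ has rank at most one, so it also defines a sign character of $G^\circ$. Every element of $G^\circ$ has a fixed point in $Z$, and its action on the tangent space there is given by the sign characters. Hence $G^\circ$ is abelian, and $A=G^\circ$ by maximality.\qedhere
\end{itemize}
\end{proof}

\subsection*{Conclusion}
It remains to pass from Theorem \ref{rough} to the Jordan constants.

\begin{theorem}\label{sharp}
For all sufficiently large $n$, the group $G$ has an abelian normal subgroup of index at most $(n+1)!$. The diffeomorphism group of the closed $n$-disc has Jordan constant $(n+1)!$, and so does the group of polynomial automorphisms of affine $n$-space over any subfield of $\mathbb R$.
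\end{theorem}
\begin{proof}
The first assertion follows from Theorem \ref{rough} for $n\geq\max(c,6)$.

Let $G$ be a finite group of polynomial automorphisms of $\mathbb R^n$. The invariant polynomial $f(x)=\sum_{g\in G}\|g(x)\|^2$ is proper and has finitely many critical values. For large $\rho$, the set $\{f\leq\rho\}$ is therefore a compact invariant $n$-manifold and a deformation retract of $\mathbb R^n$. The group $G$ acts effectively on it, so the first assertion applies.

Finally, $\Sym(n+1)$ embeds in $\mathrm O(n)$ and in $\GL_n(\mathbb Q)$, and for $n\geq4$ it has no nontrivial abelian normal subgroup. The bound is therefore attained in each case.
\end{proof}

\begin{thebibliography}{GPRV18}

\bibitem[Asc00]{Aschbacher}
M.~Aschbacher, \emph{Finite group theory}, 2nd ed., Cambridge University Press, 2000.

\bibitem[Bir21]{Birkar}
C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021), 347--405.

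\bibitem[BS64]{BS}
A.~Borel and J.-P.~Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. \textbf{39} (1964), 111--164.

\bibitem[Bre72]{Bredon}
G.~E.~Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[Col07]{Collins}
M.~J.~Collins, \emph{On Jordan's theorem for complex linear groups}, J. Group Theory \textbf{10} (2007), 411--423.

\bibitem[CPS22]{CPS}
B.~Csik\'os, L.~Pyber, and E.~Szab\'o, \emph{Finite subgroups of the homeomorphism group of a compact topological manifold are almost nilpotent}, preprint, 2022.

\bibitem[Dav08]{Davis}
M.~W.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[GPRV18]{GPRV}
S.~P.~Glasby, C.~E.~Praeger, K.~Rosa, and G.~Verret, \emph{Bounding the composition length of primitive permutation groups and completely reducible linear groups}, J. London Math. Soc. \textbf{98} (2018), 557--572.

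\bibitem[GLS98]{GLS}
D.~Gorenstein, R.~Lyons, and R.~Solomon, \emph{The classification of the finite simple groups, Number 3}, American Mathematical Society, 1998.

\bibitem[GZ13]{GZ}
A.~Guazzi and B.~Zimmermann, \emph{On finite simple groups acting on homology spheres}, Monatsh. Math. \textbf{169} (2013), 371--381.

\bibitem[KPS07]{KPS}
J.~Kempe, L.~Pyber, and A.~Shalev, \emph{Permutation groups, minimal degrees and quantum computing}, Groups Geom. Dyn. \textbf{1} (2007), 553--584.

\bibitem[Mun19]{Mundet}
I.~Mundet i Riera, \emph{Finite group actions on homology spheres and manifolds with nonzero Euler characteristic}, J. Topol. \textbf{12} (2019), 744--758.

\bibitem[Oli75]{Oliver}
R.~Oliver, \emph{Fixed-point sets of group actions on finite acyclic complexes}, Comment. Math. Helv. \textbf{50} (1975), 155--177.

\bibitem[Pop14]{Popov}
V.~L.~Popov, \emph{Jordan groups and automorphism groups of algebraic varieties}, Automorphisms in birational and affine geometry, Springer, 2014, 185--213.

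\bibitem[PS80]{PraegerSaxl}
C.~E.~Praeger and J.~Saxl, \emph{On the orders of primitive permutation groups}, Bull. London Math. Soc. \textbf{12} (1980), 303--307.

\bibitem[PS16]{PS}
Yu.~Prokhorov and C.~Shramov, \emph{Jordan property for Cremona groups}, Amer. J. Math. \textbf{138} (2016), 403--418.

\end{thebibliography}
\end{document}
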